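\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\sB}{\mathscr B}
\newcommand{\Oh}{\widehat{\mathscr O}}
\newcommand{\BB}{\mathbb B}
\newcommand{\la}{\mathrm{la}}
\newcommand{\Rla}[1]{R#1\text{-}\la}
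\newcommand{\proet}{\mathrm{pro\acute et}}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\FF}{\mathrm{FF}}
\DeclareMathOperator{\JL}{JL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spa}{Spa}

\title{A finiteness theorem for the locally analytic Jacquet--Langlands functor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Pi$ be an admissible locally analytic representation of $\mathrm{GL}_n(F)$, with $F/\Qp$ finite. We prove that the groups $H^i_{\proet}(\mathbb P^{n-1}_C,\cF_\Pi\otimes\Oh)$ are admissible locally analytic representations of $D^\times$, and that the same finiteness holds over every compact annulus of the Fargues--Fontaine curve. No unitarity and no infinitesimal character is assumed. This is the locally analytic counterpart of Scholze's finiteness theorem, and it answers a question of Dospinescu and Rodr\'iguez Camargo. With $\Qp$-coefficients, where admissibility fails, we show that the multiplicity spaces are built from Banach--Colmez spaces and that generalized infinitesimal characters are preserved.
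\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Fix an integer $n\ge2$ and two finite extensions $F$, $E$ of $\Qp$. We write
\[
 C=\widehat{\overline F},\qquad G=\mathrm{GL}_n(F),\qquad X=\mathbb P^{n-1}_C,
\]
and $D$ for the division algebra with centre $F$ and invariant $1/n$. The Gross--Hopkins period map makes the Lubin--Tate space $\cM$ of infinite level into a $D^\times$-equivariant $G$-torsor over $X$. An $E$-representation $\Pi$ of $G$ therefore gives a pro-\'etale sheaf $\cF_\Pi$ on $X$, and complexes of solid $D^\times$-representations
\[
 \JL_{\sB}(\Pi)=R\Gamma_{\proet}(X,\cF_\Pi\otimes^{L,\square}_{\Qp}\sB),
 \qquad \sB\in\{\Qp,\Oh,\BB_J\}.
\]
Here $J\subset(0,\infty)$ is a compact interval with rational endpoints. The ring $B_J=\BB_J(C)$ is the ring of functions on an annulus $\mathcal Y_J$ over the Fargues--Fontaine curve $\FF$ of $C^\flat$. We abbreviate $\JL=\JL_{\Qp}$ and $\JL^i_\sB=H^i\JL_\sB$. Analyticity is always over $\Qp$, so locally $F$-analytic representations are included.

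Scholze's finiteness theorem \cite{S18} says that $\JL^i$ preserves admissibility for smooth $p$-power torsion representations, and hence for unitary Banach representations. Hansen and Mann \cite{HM} revisit it with six functors. Dospinescu and Rodr\'iguez Camargo ask for a Jacquet--Langlands functor on admissible locally analytic representations, compatible with Scholze's \cite[Question~1.1]{DRC}. They prove that $\JL$ commutes with locally analytic vectors. This settles the case where $\Pi$ is the space of locally analytic vectors of an admissible unitary Banach representation; see \cite{LSW} for computations in that case. Xiao \cite{X} treats general $\Pi$ and bounds the amplitude of all three complexes by $[0,2(n-1)]$, leaving the size of their cohomology open.

Scholze's argument needs a $G$-stable lattice, and without one the naive statement is false. For the standard representation of $\mathrm{GL}_2(\Qp)$, infinite-dimensional Banach spaces already occur in $\JL^*(\Pi)$ \cite[Example~1.1.2]{ALM}. Our main result is that the failure disappears once the coefficients are enlarged.

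\begin{theorem}[Theorem~\ref{thm:main}]\label{intro:O}
Let $\Pi$ be an admissible locally analytic representation of $G$. Then every $\JL^i_{\Oh}(\Pi)$ is an admissible locally analytic representation of $D^\times$ over $C$. In particular it is Hausdorff and of compact type.
\end{theorem}

If $\pi$ is an admissible unitary Banach representation, then $\JL^i_{\Oh}(\pi^{\la})=\JL^i(\pi)^{\la}\widehat\otimes C$, by Scholze's primitive comparison and \cite[Proposition~2.19]{X}. So $\JL^*_{\Oh}$ is a functor of the kind asked for in \cite{DRC}. It is the fibre at one point of a family over the curve. For a uniform pro-$p$ group $H$, let $\cD_r(H,B_J)$ be the Banach distribution algebra of radius $r$ with coefficients in $B_J$.

\begin{theorem}[Theorem~\ref{thm:main}]\label{intro:B}
Let $\Pi$ be as above and let $H\subset D^\times$ be a sufficiently small uniform open subgroup. There are bounded complexes $P_r$ of finitely generated projective $\cD_r(H,B_J)$-modules, compatible up to homotopy with base change in $r$, such that
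\[
 \JL_{\BB_J}(\Pi)\simeq\varinjlim_{r\to1}\Hom^{\mathrm{cont}}_{B_J}(P_r,B_J).
\]
\end{theorem}

This tells us what replaces admissibility for $\Qp$-coefficients.

\begin{theorem}[Theorem~\ref{thm:BC}]
Let $\Pi$ be as above, and let $\sigma$ be a finite-dimensional continuous representation of a compact open subgroup $H'\subset D^\times$. There are natural $W_F$-equivariant coherent sheaves $\cE^i$ on $\FF$ and exact sequences
\[
 0\to H^1(\FF,\cE^{i-1})\to H^i\bigl(H',\sigma\otimes\JL(\Pi)\bigr)\to H^0(\FF,\cE^i)\to0 .
\]
\end{theorem}

For finite-dimensional $\Pi$, finiteness over the curve is a case of the results on $\Qp$-local systems in \cite{ALM,LNRZ}.

Infinitesimal characters are known to be preserved in the unitary case \cite[Theorem~7.2.2]{DRC} and for $\sB=\Oh$ \cite[Proposition~2.21]{X}. The other cases are left open in \cite{X}, because primitive comparison fails. We settle them up to nilpotents. Let $\jmath$ be the canonical isomorphism from the centre $Z(\mathfrak g)$ of $U(\Lie G)$ to the centre of $U(\Lie D^\times)$.

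\begin{theorem}[Theorem~\ref{thm:inf}]\label{intro:inf}
Let $\sB\in\{\Qp,\BB_J\}$. There is an integer $N$ such that, for every locally analytic representation $\Pi$ of compact type with infinitesimal character $\chi$,
\[
 (\jmath(z)-\chi(z))^N\,\JL^i_\sB(\Pi)=0\qquad(z\in Z(\mathfrak g),\ i\in\mathbb Z).
\]
\end{theorem}

We do not prove that one can take $N=1$.

The proof of Theorems~\ref{intro:O} and~\ref{intro:B} is modelled on the fact that a Banach space of compact type is finite-dimensional. We show that the complex
\[
 R\Gamma\bigl(H,\cD_r(H)\otimes\JL_\sB(\Pi)\bigr)
\]
is of compact type over the distribution algebra, because $X$ is proper. We also show that it is quasi-isomorphic to a complex of Banach modules. This second fact is local on $X$. It comes from the admissibility of $\Pi$, after passing to the Drinfeld tower by the comparison of locally analytic vectors in \cite{DRC}. A Fredholm argument then shows that the complex is perfect. No lattice has to be compatible with the gluing of charts, which is why unitarity is not needed.

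The use of shrinking covers goes back to Cartan--Serre and Kiehl \cite{Kie}. It was adapted to $\cO^+/p$ by Scholze \cite{S13} and to period sheaves by Kedlaya--Liu \cite{KL2}. Our Fredholm argument is a concrete relative of the principle that compact nuclear objects are dualizable \cite{CS}. The passage from representations to systems of $\cD_r(H)$-modules follows \cite{RJRC}.

For Theorem~\ref{intro:inf} we show that the actions of the two Lie algebras are conjugate by the period matrix. This extends to a whole annulus the identification of horizontal actions in \cite[Theorem~6.3.1]{DRC}. Jiang's local model \cite{Jia} gives a related description over $B^+_{\mathrm{dR}}$ for Shimura varieties.

\paragraph{Outline of paper}
Section~\ref{sec:criterion} proves a general criterion for admissibility (Theorem~\ref{thm:criterion}). Section~\ref{sec:finiteness} checks it for $\JL_\sB(\Pi)$ and then treats $\Qp$-coefficients. Section~\ref{sec:inf} concerns infinitesimal characters.

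\section{A criterion for admissibility}\label{sec:criterion}

Admissibility over $E$ is equivalent to admissibility over $\Qp$, and $E$ acts on all our complexes by functoriality. We therefore work over $\Qp$. Unadorned tensor products are solid tensor products over $\Qp$. Banach spaces are flat for this product, and on them it is the completed tensor product. We write $\cL(V,V')$ for the space of continuous linear maps and $V^*$ for the dual. Recall that exact complexes of $\Qp$-Banach spaces split.

Let $H$ be a uniform pro-$p$ group. We compute $R\Gamma(H,V)$ with Lazard's finite free resolution of $\Zp$ over $\Zp[[H]]$. It then has a natural \emph{Lazard filtration} with $\dim H+1$ graded pieces, each a finite sum of shifts of $V$. Put
\[
 V^{\Rla H}=R\Gamma(H,C^{\la}(H)\otimes V),
\]
and call $V$ locally analytic if $V^{\Rla H}\to V$ is an equivalence. We use the following facts from \cite[Theorems~A and~D]{RJRC}. The functor $(-)^{\Rla H}$ is right adjoint to the inclusion of locally analytic complexes. A complex is locally analytic if and only if its cohomology is, and classical locally analytic representations on LB spaces are examples. For locally analytic $Y$,
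\begin{equation}\label{eq:la}
 R\Gamma(H,Y\otimes V)\simeq R\Gamma(H,Y\otimes V^{\Rla H}),\qquad
 H^j(H,Y)=H^j(\Lie H,Y)^H .
\end{equation}

Let $r$ run through an increasing sequence in $p^{\mathbb Q}\cap(1/p,1)$ with limit $1$. The Banach distribution algebras $\cD_r=\cD_r(H)$ are noetherian and flat over $\Zp[[H]]$. For $r<r'$ the map $\cD_{r'}\to\cD_r$ is flat and compact with dense image \cite[\S\S4,~6]{ST}. The spaces $\cC_r=\cD_r^*$ have union $C^{\la}(H)$. We call a Banach representation \emph{analytic} if the action is continuous for the operator norm. Equivalently, it is a Banach $\cD_r$-module for some $r$.

\begin{definition}\label{def:adm}
Let $A$ be a commutative Banach $\Qp$-algebra and put $\cD_r(H,A)=\cD_r\otimes A$. A complex $\pi$ of solid $A$-linear representations of $H$ is \emph{admissible over $A$} if it is locally analytic and, for every $r$,
\[
 L_r(\pi)=R\Gamma(H,\cD_r\otimes\pi)
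\]
is a perfect complex of solid right $\cD_r(H,A)$-modules.
\end{definition}

Proposition~\ref{prop:coadm} compares this with the usual notion. To state our criterion we need a notion of compact map between complexes.

Let $R$ be a Banach $\Qp$-algebra, possibly noncommutative, with a fixed open bounded $\Zp$-subalgebra $R^+$. A \emph{Banach complex} is a bounded complex of Banach $R$-modules. Let $\mathrm D_{\mathrm{Ban}}(R)$ be the homotopy category of these, localized at quasi-isomorphisms. Every Banach complex $M$ has a lattice $M^+$, meaning a subcomplex of open bounded $R^+$-submodules. Consider the exact functor
\[
 q\colon \mathrm D_{\mathrm{Ban}}(R)\longrightarrow
 \Bigl(\prod_{m\ge1}\mathrm D(R^+)/\Perf(R^+)\Bigr)[1/p],
 \qquad M\longmapsto(M^+/p^m)_m .
\]
On the right, $p$ is inverted on morphism groups, so the choice of lattice does not matter. If $M$ is acyclic, the open mapping theorem shows that a power of $p$ kills $H^*(M^+)$, and hence that a power of $p$ kills $M^+$ in $\mathrm D(R^+)$. So $q$ is well defined.

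A morphism is \emph{compact} if $q$ kills it. For a chain map $f\colon M^+\to N^+$, this means that for some $c$ and all $m$, the reduction of $p^cf$ modulo $p^m$ factors through a perfect complex in $\mathrm D(R^+)$.

We will often use the following observation in a triangulated category. If $(f_1,f_2,f_3)$ and $(g_1,g_2,g_3)$ are composable morphisms of distinguished triangles, then
\begin{equation}\label{eq:nil}
 f_3=0\text{ and }g_1=0\quad\Longrightarrow\quad g_2f_2=0 .
\end{equation}
Thus, for complexes filtered in $\ell$ steps, a composite of $\ell$ filtered maps that are compact on graded pieces is compact.

\begin{definition}
An \emph{LB complex} $M=\bigcup_hM_h$ is a sequence of Banach complexes in a fixed range of degrees, with injective continuous transition maps.
\begin{enumerate}[label=(\arabic*)]
\item $M$ is \emph{of compact type} if for every $h$ some map $M_h\to M_{h'}$ is compact.
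\item $M$ is \emph{stationary} if each system $(H^i(M_h))_h$ is isomorphic to a constant one as an ind-object of abstract vector spaces.
\end{enumerate}
\end{definition}

Condition (2) says that $H^i(M_h)\to H^i(M)$ is onto for large $h$, and that for every $h$ its kernel dies in some $H^i(M_{h'})$. Constant ind-objects are stable under kernels, cokernels, extensions and retracts. So stationarity passes to cones and retracts.

\begin{maintheorem}\label{thm:criterion}
Let $M$ be an LB complex over $A$, with compatible continuous $A$-linear actions of $H$ on the $M_h$. Assume that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $M$ is locally analytic;
\item $M$ is of compact type over $A$;
\item $R\Gamma(H,Y\otimes M)$ is stationary for every analytic Banach representation $Y$ of $H$.
\end{enumerate}
Then $M$ is admissible over $A$.
\end{maintheorem}

\subsection{Two lemmas on Banach complexes}

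\begin{lemma}\label{lem:fredholm}
If $M$ is a Banach complex with $q(M)=0$, then $M$ is perfect in $\mathrm D(R)$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the termwise $p$-adic completion of a bounded above free resolution of $M^+$. Since $M^+$ is derived $p$-complete, $\Phi\to M^+$ is a quasi-isomorphism. Morphisms in $\mathrm D(R^+)$ from $\Phi$ to a complex of $p$-complete modules are homotopy classes of chain maps.

By hypothesis, for some $c$ the map $p^c\colon\Phi\to\Phi/p^{c+1}$ is homotopic to a composite $\Phi\xrightarrow{\alpha}Q\to\Phi/p^{c+1}$. Here $Q$ is a bounded complex of finitely generated projective modules. Lift the second map to a graded map $\beta\colon Q\to\Phi$, and lift the homotopy to a graded endomorphism $s$ of $\Phi$. Then
\[
 p^c-\beta\alpha-(ds+sd)=p^{c+1}\psi
\]
for a graded endomorphism $\psi$ of $\Phi$, and $1-p\psi$ is invertible. So the null-homotopic chain map $v=p^{-c}(ds+sd)$ of $\Phi[1/p]$ has the form
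\[
 v=(1-p\psi)(1-\beta'\alpha),\qquad\beta'=p^{-c}(1-p\psi)^{-1}\beta .
\]

The maps $\alpha$ and $\beta'$ give a homotopy equivalence between the cone of $1-\beta'\alpha$ on $\Phi^i[1/p]$ and the cone of $1-\alpha\beta'$ on $Q^i[1/p]$. Hence the cone of each $v^i$ is perfect, and $v^i$ is invertible for all but finitely many $i$. Filtering by degree shows that the cone of $v$ is perfect. As $v$ is null-homotopic, $\Phi[1/p]\simeq M$ is a direct summand of this cone.
\end{proof}

\begin{lemma}\label{lem:LB}
Let $M$ be an LB complex over $R$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $M$ is acyclic, then for every $h$ some $M_h\to M_{h'}$ has a continuous $\Qp$-linear null-homotopy. In particular $M$ is stationary, and is acyclic as a solid complex.
\item If $M$ is stationary, then for every $h$ there is a Banach complex $N$ with continuous inclusions $M_h\subset N\subset M_{h'}$ such that $N\to M$ is a quasi-isomorphism.
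\item Let $(M_h\to M'_h)_h$ be a map of LB complexes inducing a quasi-isomorphism $M\to M'$. If for every $h$ some $M_h\to M'_{h'}$ is compact, then $M$ is of compact type.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $f$ be a continuous linear map from a Banach space $V$ to the $i$-cocycles of some stage. The images in $V$ of the Banach spaces
\[
 \{(v,x)\in V\times M^{i-1}_{h'}:f(v)=dx\}
\]
cover $V$. By Baire's theorem and the open mapping theorem, one of these spaces surjects onto $V$. The surjection splits, so $f$ lifts continuously to $M^{i-1}_{h'}$. Now construct the homotopy by descending induction on the degree.

(2) By descending induction on $i$, choose $h_{i-1}\ge h_i\ge h$ such that $H^i(M_{h_i})\to H^i(M)$ is onto and its kernel dies in $H^i(M_{h_{i-1}})$. Put
\[
 N^i=\{x\in M^i_{h_i}:dx\in M^{i+1}_{h_{i+1}}\},
\]
with the graph norm. Then $H^i(N)$ is the image of $H^i(M_{h_i})$ in $H^i(M_{h_{i-1}})$, which is $H^i(M)$.

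(3) Let $Z_h$ be the cone of $M_h\to M'_h$. By (1) and (2), for every $h'$ some $Z_{h'}\to Z_{h''}$ factors through an acyclic Banach complex, so it vanishes in $\mathrm D_{\mathrm{Ban}}(R)$. Hence $M_{h'}\to M_{h''}$ factors through $M'_{h'}$ in that category. So $M_h\to M_{h''}$ factors through the compact map $M_h\to M'_{h'}$.
\end{proof}

\subsection{Proof of the criterion}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
We work with right modules over $R=\cD_r(H,A)$. Take $R^+=\cD_r^+\widehat\otimes A^+$, where $\cD_r^+$ is the unit ball. The ring $R^+/p^m$ is free over $A^+/p^m$, so
\[
 (\cD_r^+\widehat\otimes M_h^+)/p^m\simeq R^+\otimes^L_{A^+}M_h^+/p^m .
\]
By (b), $\cD_r\otimes M$ is therefore of compact type over $R$. By \eqref{eq:nil} and the Lazard filtration, so is $L=R\Gamma(H,\cD_r\otimes M)$.

By (c), $L$ is also stationary. Using Lemma~\ref{lem:LB}(2) twice, we find
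\[
 N\subset L_h\longrightarrow L_{h'}\subset N'
\]
with the middle map compact and with $N$, $N'$ Banach complexes quasi-isomorphic to $L$. The map $N\to N'$ is a compact isomorphism in $\mathrm D_{\mathrm{Ban}}(R)$, so $q(N)=0$. Lemma~\ref{lem:fredholm} gives a quasi-isomorphism $Q\to N$ from a bounded complex of finitely generated projective $R$-modules. It is automatically continuous. By Lemma~\ref{lem:LB}(1), $Q\to L$ is an equivalence of solid complexes.
\end{proof}

The algebra $\cD(H,C)=\varprojlim_r\cD_r(H,C)$ is Fr\'echet--Stein for $H$ open in $D^\times$. This is due to Schneider--Teitelbaum \cite{ST} for discretely valued coefficient fields, and to Ardakov \cite[\S6]{Ard} in general. An admissible locally analytic representation over $C$ is the dual $\varinjlim_kN_k^*$ of a coadmissible module $\varprojlim_kN_k$, where duals are now taken over $C$.

\begin{proposition}\label{prop:coadm}
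Let $\pi$ be admissible over $A$. There are bounded complexes $P_r$ of finitely generated projective left $\cD_r(H,A)$-modules with
\[
 \cD_r(H,A)\otimes_{\cD_{r'}(H,A)}P_{r'}\simeq P_r\quad(r<r'),\qquad
 \pi\simeq\varinjlim_r\cL_A(P_r,A).
\]
If $A=C$ and $H$ is open in $D^\times$, each $H^i(\pi)$ is an admissible locally analytic representation.
\end{proposition}

\begin{proof}
Represent $L_r(\pi)$ by a bounded complex $Q_r$ of finitely generated projective modules, and let $P_r$ be its dual over $\cD_r(H,A)$. Lazard's resolution is finite free. So for every solid left $\cD_r(H,A)$-module $Y$,
\begin{equation}\label{eq:coeff}
 Q_r\otimes_{\cD_r(H,A)}Y\simeq R\Gamma(H,Y\otimes^L_A\pi).
\end{equation}
Applying this at $r'$ to $Y=\cD_r(H,A)$ gives the compatibility with base change.

Next take $Y=\cL(\cD_r,A)$. The left side of \eqref{eq:coeff} becomes $\cL_A(P_r,A)$. Since the maps $\cD_{r'}\to\cD_r$ are compact, $\varinjlim_r\cL(\cD_r,A)=C^{\la}(H)\otimes A$. So the colimit of the right sides is $\pi^{\Rla H}=\pi$.

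Now let $A=C$ and choose a Fr\'echet--Stein presentation $\cD(H,C)=\varprojlim_kR_k$. The systems $(R_k)$ and $(\cD_r(H,C))$ are interleaved. After base change we may therefore regard our complexes as complexes $P_k$ over $R_k$. The $R_k$ are noetherian with flat transition maps, so the modules $N_k=H^{-i}(P_k)$ define a coadmissible module.

The differentials of $P_k$ have closed image, because $R_k$ is noetherian. Closed subspaces of a $C$-Banach space of countable type are complemented \cite[Proposition~10.5]{NFA}. Hence $H^i(P_k^*)=N_k^*$, and $H^i(\pi)=\varinjlim_kN_k^*$.
\end{proof}

\subsection{Cohomology of an admissible representation}

The next result will supply condition (c). A representation $\Pi$ of compact type of a compact group is a union $\bigcup_h\Pi_h$ of continuous Banach representations \cite[Lemma~2.13]{X}. Any two presentations by Banach spaces are interleaved, so we may take the transition maps to be compact.

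\begin{proposition}\label{prop:stationary}
Let $\Pi$ be an admissible locally analytic representation of a uniform group $H$. Let $W$ be a bounded complex of continuous Banach representations of $H$ which is locally analytic as a complex. Then $R\Gamma(H,\Pi\otimes W)=\bigcup_hR\Gamma(H,\Pi_h\otimes W)$ is stationary.
\end{proposition}

The terms of $W$ need not be locally analytic. Step~1 below is close to the vanishing of higher analytic vectors proved by Agrawal and Strauch \cite{AS}.

\begin{proof}
Write $\mathbf H^i(W)$ for the ind-object $\bigl(H^iR\Gamma(H,\Pi_h\otimes W)\bigr)_h$.

\emph{Step 1: $W=Y$ is a single analytic Banach representation.} Write $\Pi^*=\varprojlim_rN_r$, with $N_r$ finitely generated over $\cD_r$ and $N_r=\cD_r\otimes_{\cD_{r'}}N_{r'}$. The transition maps are compact and $\Pi=\varinjlim_rN_r^*$. So the systems $(\Pi_h\otimes Y)_h$ and $(\cL(N_r,Y))_r$ are interleaved. Take $r$ so large that $Y$ is a $\cD_r$-module.

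The maps $g\mapsto g^{\pm1}\otimes g$ extend to bounded maps $\cD_r\to\cD_r\otimes\cD_r$. Indeed, for a basis element $g$ of $H$ and $b=g-1$, the coproduct of $b$ is $b\otimes1+1\otimes b+b\otimes b$, and its antipode is $-g^{-1}b$. So $\phi\mapsto(g\mapsto g^{-1}\phi(g))$ is an automorphism of $\cL(\cD_r,Y)$. It turns the diagonal action of $H$ into the action on $\cD_r$ alone.

By flatness, Lazard's resolution tensored with $\cD_r$ is a resolution of $\Qp$ by Banach spaces, and it splits. Hence $R\Gamma(H,\cL(\cD_r,Y))$ is concentrated in degree $0$, where it equals $\Hom_{\cD_r}(\cD_r,Y)$. Resolving $N_r$ by finite free modules, we get
\[
 H^i(H,\cL(N_r,Y))=\Ext^i_{\cD_r}(N_r,Y).
\]
A resolution of $N_{r'}$ base changes to one of $N_r$. So the transition maps between these groups are isomorphisms.

\emph{Step 2: the general case.} Put
\[
 W_r=R\Gamma(H,\cC_r\otimes W),\qquad W_\infty=R\Gamma(H,C(H,\Qp)\otimes W),
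\]
with $H$ acting through the remaining translation action on functions. There is an equivariant quasi-isomorphism $W\to W_\infty$. The terms of $W_r$ are analytic, so $\mathbf H^i(W_r)$ is constant by Step~1.

Let $Z_r$ be the cone of $W_r\to W_\infty$. The hypothesis on $W$ says that $\bigcup_rZ_r$ is acyclic. By Lemma~\ref{lem:LB}(1), for every $r$ there is $r'$ such that $\Pi_h\otimes Z_r\to\Pi_h\otimes Z_{r'}$ is null-homotopic for all $h$ at once. Composing $\dim H+1$ such maps and using the Lazard filtration, we find $r_0<r_1<r_2$ for which both maps
\[
 \mathbf H^*(Z_{r_0})\to\mathbf H^*(Z_{r_1})\to\mathbf H^*(Z_{r_2})
\]
vanish. The first vanishing shows that $\mathbf H^i(W_{r_1})\to\mathbf H^i(W_\infty)$ is onto. The second shows that its kernel dies in $\mathbf H^i(W_{r_2})$. Thus $\mathbf H^i(W)$ is the image of $\mathbf H^i(W_{r_1})\to\mathbf H^i(W_{r_2})$, and it is constant.
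\end{proof}

\section{Finiteness of Jacquet--Langlands}\label{sec:finiteness}

In this section $(\sB,A)$ is $(\Oh,C)$ or $(\BB_J,B_J)$, and $\Pi$ is a locally analytic representation of $G$ of compact type. Put $K=\mathrm{GL}_n(\cO_F)$, and fix a uniform open normal subgroup $K_0\subset K$.

\subsection{Overconvergent charts and a \v Cech model}

By \cite[Proposition~2.1]{X}, there are coordinates $[y_0:\dots:y_{n-1}]$ on $X$ such that the period map $\cM/K\to X$ has a section $\sigma_i$ over each polydisc $U_i(1)$, where
\[
 U_i(a)=\{|y_j|\le a|y_i|\text{ for all }j\}.
\]
The period map is \'etale in the sense of Berkovich. So it is a local isomorphism along the compact set $\sigma_i(U_i(1))$ \cite[Theorem~3.4.1]{Ber}. It is injective on that set, hence on a neighbourhood of it. Thus the $\sigma_i$ extend to $U_i(a_0)$ for some $a_0>1$ in $p^{\mathbb Q}$. From now on $a$ and $b$ lie in $p^{\mathbb Q}\cap(1,a_0]$.

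Let $T_i\subset\cM$ be the preimage of $\sigma_i(U_i(a_0))$. It is a $K$-torsor over $U_i(a_0)$. The set $\sigma_i(U_i(a_0))$ is open and closed in a rational subset of a closed polydisc of $\cM/K$. The tower over such a polydisc is affinoid perfectoid (\cite[\S6.4]{SW}, \cite[\S2]{Wei}), so $T_i$ is too.

For a nonempty $I\subset\{0,\dots,n-1\}$ put
\[
 U_I(a)=\bigcap_{i\in I}U_i(a),\qquad T_I(a)=T_{\min I}\times_XU_I(a).
\]
Let $\widetilde T_I(a)$ be the fibre product over $U_I(a)$ of the restrictions of all $T_i$, $i\in I$. It is an affinoid perfectoid $K^I$-torsor, functorial in $I$. Each $U_I(a)$ is a rational subset of a polydisc, hence of a torus. For $b<a$, the subset $U_I(b)$ is strictly contained in $U_I(a)$.

Let $H\subset D^\times$ be a sufficiently small uniform open subgroup. It stabilizes the quasi-compact open sets $T_i$. It acts on $X$ by matrices close to $1$, so it also stabilizes every $U_i(a)$.

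Write $\Pi=\bigcup_h\Pi_h$ with $K$-stable Banach stages and compact transition maps. The torsor $T_i$ and the representation $\Pi_h$ define a subsheaf $\cF_{h,i}$ of $\cF_\Pi|_{U_i(a_0)}$. The transition function $|T_i\times_XT_j|\to G$ has compact image, so it meets finitely many $K$-cosets. After passing to a subsequence of stages, we thus have $\cF_{h,i}\subset\cF_{h+1,j}$ on all overlaps. Put
\[
 C_h(I,a)=\tau_{\le\dim K}\,C^\bullet_{\mathrm{cont}}\bigl(K^I,\Pi_{h+|I|}\otimes\sB(\widetilde T_I(a))\bigr),
\]
where $K^I$ acts on $\Pi$ through the factor $\min I$. Before truncation this is the \v Cech complex of $\cF_{h+|I|,\min I}\otimes\sB$ for the cover $\widetilde T_I(a)\to U_I(a)$. It computes the solid cohomology of that sheaf on $U_I(a)$, which vanishes above degree $n-1$ \cite[Lemma~1.15 and Theorem~1.18]{X}. So the truncation does not change the cohomology.

The inclusions of sheaves give restriction maps $C_h(I,a)\to C_h(I',a)$ for $I\subset I'$. Let $M_h(a)$ be the total complex of the resulting alternating \v Cech complex. Cohomology on $U_I(a)$ commutes with the colimit over $h$. Hence
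\begin{equation}\label{eq:model}
 \JL_\sB(\Pi)\simeq M(a):=\bigcup_hM_h(a)
\end{equation}
as solid $A$-linear representations of $H$, compatibly with restriction in $a$.

The cover $T_I(a)$ computes the same local cohomology as $\widetilde T_I(a)$. Restriction and corestriction along $K_0\subset K$ therefore show that, up to quasi-isomorphism,
\begin{equation}\label{eq:retract}
 C_h(I,a)\ \text{ is a retract of }\ R\Gamma\bigl(K_0,\Pi_{h+|I|}\otimes\sB(T_I(a))\bigr).
\end{equation}
The chain maps involved are $H$-equivariant and natural in $h$ and $a$.

\subsection{Compactness of restriction}

For an affinoid perfectoid $T$ over $C$, let $\sB^+(T)$ be $\Oh^+(T)$ if $\sB=\Oh$. If $\sB=\BB_J$, let it be the completion of $\mathbb A_{\inf}(T)[p/[\bar a_J],[\bar b_J]/p]$, in the notation of \cite[\S1.3.2]{X}. Put $A^+=\sB^+(C)$. Choose $\varpi=(p^\flat)^{1/p^k}$ with $k$ large, and let $\tau$ be the image of $[\varpi]$ in $A^+$.

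Then $\sB^+(T)$ is $\tau$-torsion-free, $\tau$ divides $p$, and $p$ divides some $\tau^e$. Moreover $A^+/\tau$ is free over $\cO_{C^\flat}/\varpi$, and
\begin{equation}\label{eq:modtau}
 \sB^+(T)/\tau=\bigl(\Oh^{\flat,+}(T)/\varpi\bigr)\otimes_{\cO_{C^\flat}/\varpi}A^+/\tau .
\end{equation}
For $\BB_J$ this follows from the presentation $\sB^+(T)/[\bar a_J]=(\Oh^{\flat,+}(T)/\bar a_J)[x_0,x_1]/(x_0x_1-\bar b_J/\bar a_J)$ recalled in \emph{loc.\ cit.}

We use the following result of Scholze \cite[Lemma~5.6 and Proposition~2.6]{S13}. Let $V$ be an affinoid over $C$ with a map to a torus that is a composite of rational embeddings and finite \'etale maps. Let $V'$ be a rational subset strictly contained in $V$. Then the image of
\begin{equation}\label{eq:scholze}
 H^j_{\et}(V,\cO^+/p)\longrightarrow H^j_{\et}(V',\cO^+/p)
\end{equation}
is almost finitely generated over $\cO_C$, hence almost finitely presented.

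\begin{lemma}\label{lem:finitecoeff}
Let $N$ be a finite $\Zp[[K_0]]$-module and put $V_N(a)=R\Gamma(K_0,N\otimes_{\Zp}\sB^+(T_I(a)))$. For $b<a$, the map $p\cdot\mathrm{res}\colon V_N(a)\to V_N(b)$ factors through a perfect complex in $\mathrm D(A^+)$.
\end{lemma}

\begin{proof}
Consider families $(V(a))_a$ of complexes of $A^+$-modules with restriction maps. Call a family \emph{negligible} if $[\epsilon]\cdot\mathrm{res}$ vanishes in $\mathrm D(A^+)/\Perf(A^+)$ for all $b<a$ and all $\epsilon\in\mathfrak m_{C^\flat}$. Negligible families are stable under shifts and retracts. They are stable under cones by \eqref{eq:nil}, applied with $\epsilon^{1/2}$ and a radius between $b$ and $a$. As $\tau$ divides $p$, it is enough to show that $V_N$ is negligible.

Put $V(a)=R\Gamma(K_0,\sB^+(T_I(a)))$. By \eqref{eq:modtau},
\[
 H^j(V(a)/\tau)=H^j\bigl(K_0,\Oh^{\flat,+}(T_I(a))/\varpi\bigr)\otimes_{\cO_{C^\flat}/\varpi}A^+/\tau .
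\]
Up to a Frobenius twist, the first factor is almost isomorphic to $H^j_{\et}(T_I(a)/K_0,\cO^+/p)$. By \eqref{eq:scholze}, the map $\epsilon\cdot\mathrm{res}$ on this factor passes through a finitely presented $\cO_{C^\flat}/\varpi$-module. Such a module is a finite sum of modules $\cO_{C^\flat}/x$ with $x\mid\varpi$. Its base change is a finite sum of the perfect modules $A^+/[x]$. Hence each family $H^j(V/\tau)$ is negligible.

It follows in turn that $V/\tau$, $V/\tau^e$ and the cone of $p$ on $V/\tau^e$ are negligible. The last is also the cone of $\tau^e=0$ on $V/p$, so it has $V/p=V_{\mathbb F_p}$ as a retract. Finally $K_0$ is pro-$p$, so $N$ is a successive extension of copies of $\mathbb F_p$.
\end{proof}

\begin{proposition}\label{prop:compact}
The LB complex $M(a)$ is of compact type over $A$.
\end{proposition}

\begin{proof}
Choose $K$-stable lattices $\Lambda\subset\Pi_h$ and $\Lambda'\subset\Pi_{h+1}$ with $\Lambda\subset\Lambda'$. The transition map is compact, so the image $N$ of $\Lambda$ in $\Lambda'/p^m$ is finite. For $b<a$, the reduction modulo $p^m$ of
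\[
 R\Gamma\bigl(K_0,\Lambda\widehat\otimes\sB^+(T_I(a))\bigr)\longrightarrow
 R\Gamma\bigl(K_0,\Lambda'\widehat\otimes\sB^+(T_I(b))\bigr)
\]
factors through $V_N(a)\to V_N(b)$. By Lemma~\ref{lem:finitecoeff} the displayed map is compact, with $c=1$.

By \eqref{eq:retract}, each $C_h(I,a)\to C_{h+1}(I,b)$ is compact. The \v Cech filtration has $n$ steps. Inserting $n-1$ radii between $b$ and $a$, we see that $M_h(a)\to M_{h+n}(b)$ is compact. Since $M(a)\to M(b)$ is a quasi-isomorphism by \eqref{eq:model}, Lemma~\ref{lem:LB}(3) applies.
\end{proof}

\subsection{The finiteness theorem}

The Drinfeld tower enters through \cite[Theorem~6.1.1]{DRC}. For $T=T_I(a)$ it says that the natural maps
\begin{equation}\label{eq:DRC}
 \sB(T)^{\Rla H}\longleftarrow\sB(T)^{\Rla{(K_0\times H)}}\longrightarrow\sB(T)^{\Rla{K_0}}
\end{equation}
are equivalences. The case of $\Oh$ follows from that of a suitable $\BB_J$ by reducing modulo a generator of $\ker\theta$.

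\begin{lemma}\label{lem:swap}
Let $H_1$, $H_2$ be the groups $K_0$, $H$ in either order. If $Y$ is a locally analytic representation of $H_1$, then $R\Gamma(H_1,Y\otimes\sB(T))$ is locally analytic for $H_2$.
\end{lemma}

\begin{proof}
By \eqref{eq:la} the complex is $R\Gamma(H_1,Y\otimes\sB(T)^{\Rla{H_1}})$. The functor $(-)^{\Rla{H_2}}$ commutes with $R\Gamma(H_1,Y\otimes-)$. By \eqref{eq:DRC} it does not change $\sB(T)^{\Rla{H_1}}$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\Pi$ be an admissible locally analytic representation of $G$. Then $\JL_{\BB_J}(\Pi)$ is admissible over $B_J$ and $\JL_{\Oh}(\Pi)$ is admissible over $C$. In particular, Theorems~\ref{intro:O} and~\ref{intro:B} hold.
\end{theorem}

\begin{proof}
We check the conditions of Theorem~\ref{thm:criterion} for $M(a)$. Condition (a) follows from \eqref{eq:retract} and Lemma~\ref{lem:swap} with $Y=\Pi$. Condition (b) is Proposition~\ref{prop:compact}.

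For (c), let $Y$ be an analytic Banach representation of $H$. By the \v Cech filtration and \eqref{eq:retract}, it is enough to prove stationarity of
\[
 R\Gamma\bigl(H,Y\otimes R\Gamma(K_0,\Pi\otimes\sB(T))\bigr)=R\Gamma(K_0,\Pi\otimes W),
 \qquad W=R\Gamma(H,Y\otimes\sB(T)),
\]
for each $T=T_I(a)$. Now $W$ is a bounded complex of continuous Banach representations of $K_0$. It is locally analytic by Lemma~\ref{lem:swap}, used in the other order. So Proposition~\ref{prop:stationary} applies to the group $K_0$.

The last assertion is Proposition~\ref{prop:coadm}.
\end{proof}

\subsection{\texorpdfstring{$\Qp$}{Qp}-coefficients and Banach--Colmez spaces}

We need two standard facts on period sheaves. First, let $J'\subset J$ share an endpoint. Then $\mathcal Y_{J'}$ is defined in $\mathcal Y_J$ by one inequality $|f|\le1$. For affinoid perfectoid $T$, the element $x-f$ is a nonzerodivisor of $\BB_J(T)\langle x\rangle$ with quotient $\BB_{J'}(T)$ \cite[Lemma~2.8.8]{KL1}. Hence
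\begin{equation}\label{eq:shrink}
 \JL_{\BB_{J'}}(\Pi)\simeq\operatorname{cone}\bigl(x-f\ \big|\ \JL_{\BB_J}(\Pi)\otimes\Qp\langle x\rangle\bigr)
 \simeq B_{J'}\otimes^L_{B_J}\JL_{\BB_J}(\Pi).
\end{equation}
Second, the fundamental exact sequence gives a distinguished triangle
\begin{equation}\label{eq:fund}
 \JL(\Pi)\longrightarrow\JL_{\BB_{[1,p]}}(\Pi)\xrightarrow{\ \varphi-1\ }\JL_{\BB_{[1,1]}}(\Pi),
\end{equation}
as in \cite[proof of Theorem~7.2.1]{DRC}.

\begin{theorem}\label{thm:BC}
Let $\Pi$ be admissible, and let $\sigma$ be a finite-dimensional continuous representation of a compact open subgroup $H'\subset D^\times$. The modules $H^i(H',\sigma\otimes\JL_{\BB_J}(\Pi))$ are the sections of a $W_F$-equivariant coherent sheaf $\cE^i$ on $\FF$, and there are exact sequences
\[
 0\to H^1(\FF,\cE^{i-1})\to H^i\bigl(H',\sigma\otimes\JL(\Pi)\bigr)\to H^0(\FF,\cE^i)\to0 .
\]
The middle terms are all finite-dimensional if and only if all $\cE^i$ are trivial vector bundles. In that case the primitive comparison map $\JL(\Pi)\otimes C\to\JL_{\Oh}(\Pi)$ becomes an equivalence after applying $R\Gamma(H',\sigma\otimes-)$.
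\end{theorem}

\begin{proof}
Take $H\subset H'$, and take $r$ such that $\sigma$ is a $\cD_r$-module. By \eqref{eq:coeff}, the complex $R\Gamma(H,\sigma\otimes\JL_{\BB_J}(\Pi))$ is perfect over $B_J$. So is its retract $R\Gamma(H',\sigma\otimes\JL_{\BB_J}(\Pi))$.

The rings $B_J$ are principal ideal domains \cite{FF} with injective, hence flat, restriction maps. By \eqref{eq:shrink}, the cohomology modules form a coherent sheaf on $\bigcup_J\mathcal Y_J$. Frobenius descends it to $\FF$. The Weil group acts semilinearly through its action on $\cM$, which commutes with $G\times D^\times$.

For a coherent sheaf $\cE$ on $\FF$, the map $\varphi-1\colon\cE(\mathcal Y_{[1,p]})\to\cE(\mathcal Y_{[1,1]})$ has kernel $H^0(\FF,\cE)$ and cokernel $H^1(\FF,\cE)$. The exact sequences now follow from \eqref{eq:fund}.

By the classification of coherent sheaves on $\FF$ \cite{FF}, both groups are finite-dimensional exactly when $\cE$ is a trivial bundle. If all $\cE^i$ are trivial, then $H^i(H',\sigma\otimes\JL(\Pi))\otimes B_J\to\cE^i(\mathcal Y_J)$ is an isomorphism for all $i$. Derived reduction modulo $\ker\theta$ gives the last claim.
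\end{proof}

\section{Infinitesimal characters and the period matrix}\label{sec:inf}

Regard $\mathfrak g=M_n(F)$ and $\mathfrak h=D$ as Lie algebras over $\Qp$. Let $\Pi$ be any locally analytic representation of $G$ of compact type. The complexes $\JL_{\BB_J}(\Pi)$ and $\JL(\Pi)$ are locally analytic, by Lemma~\ref{lem:swap} and \eqref{eq:fund}. So $\mathfrak h$ acts on their cohomology. An element $z\in Z(\mathfrak g)$ acts there too, by functoriality in $\Pi$.

\begin{theorem}\label{thm:inf}
Let $\sB\in\{\Qp,\BB_J\}$. There is an integer $N$, independent of $\Pi$ and $z$, such that $(\jmath(z)-z)^N=0$ on every $\JL^i_\sB(\Pi)$.
\end{theorem}

Until the last step of the proof, fix $J=[r_0,r_1]$ with $r_1<pr_0$ such that $\mathcal Y_J$ contains the point defined by $\theta$. Let $\varepsilon\in C^\flat$ be a compatible system of primitive $p$-power roots of unity. Then $t=\log[\varepsilon]$ generates the kernel of $\theta\colon\BB_J\to\Oh$.

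Choose a closed point of $\FF$ outside the image of $\mathcal Y_J$. It is the divisor of an element $u=\log[w_0]$ with $w_0\in1+\mathfrak m_{C^\flat}$ \cite{FF}, and $u$ is a unit of $B_J$. Finally, fix a chart $U=U_I(a)$ and its $K$-torsor $T=T_I(a)$.

\subsection{A computation on a perfectoid disc}

For $0\ne\eta\in\mathfrak m_{C^\flat}$, let $S=S_\eta$ be the affinoid perfectoid group over $C$ whose tilt is the subgroup $\{|w-1|\le|\eta|\}$ of the perfected torus. A small open subgroup $\Gamma\subset\Zp^2$ acts on $S$ by translation through
\[
 (c_1,c_2)\longmapsto\varepsilon^{c_1}w_0^{c_2}.
\]
Let $\partial_1,\partial_2$ be the standard basis of $\Lie\Gamma$. The next lemma is a variant of Tate's argument with normalized traces.

\begin{lemma}\label{lem:disc}
The complex $\BB_J(S\times T)^{\Rla\Gamma}$ is concentrated in degree $0$, and $t\partial_2=u\partial_1$ on it.
\end{lemma}

\begin{proof}
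We have $[w-1]\equiv([w]^{1/p^m}-1)^{p^m}$ modulo $p^{m+1}$. So for large $m$, the ring $\BB_J(S\times T)$ is the localization of $\BB_J(T)\langle[w]^{\pm1/p^\infty}\rangle$ at $|z_m|\le1$, where
\[
 z_m=([w]^{1/p^m}-1)/[\eta]^{1/p^m}.
\]
Put $R_m=\BB_J(T)\langle z_m\rangle$, with the Gauss norm over the spectral norm of $\BB_J(T)$. We get a $\Gamma$-stable decomposition
\[
 \BB_J(S\times T)=R_m\oplus R_m^\perp,\qquad
 R_m^\perp=\widehat{\bigoplus_{k\in\mathbb Z[1/p],\ 0<k<p^{-m}}}R_m[w]^k .
\]

Let $\gamma_m\in\Gamma$ be the element that multiplies each $[w]^k$ by $[\varepsilon]^{p^mk}$. Put $\mu=[\varepsilon]-1$ and $\xi=\mu/\varphi^{-1}(\mu)$. Then
\[
 \gamma_m(z_m)=z_m+\mu[\eta]^{-1/p^m}[w]^{1/p^m}.
\]
The spectral norms of $\mu$ and $\xi$ are less than $1$, and that of $[\eta]^{-1/p^m}$ tends to $1$. So for large $m$, the operator $\gamma_m-1$ on $R_m$ is $\mu[\eta]^{-1/p^m}$ times an operator of norm at most $1$.

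For $0<k<p^{-m}$, the element $\mu_k=[\varepsilon]^{p^mk}-1$ divides $\varphi^{-1}(\mu)$ in $A_{\inf}$. The latter divides the unit $t/\xi$ of $B_J$. On $R_m[w]^k$ we thus have
\[
 \gamma_m-1=\mu_k\bigl(1+\xi[\eta]^{-1/p^m}\Delta_k\bigr),\qquad\|\Delta_k\|\le1 .
\]
For large $m$ it follows that $\gamma_m-1$ is invertible on $R_m^\perp$. The norm of its inverse is at most $\|\varphi^{-1}(\mu)^{-1}\|$, independently of $m$.

On a fixed $\cC_r=\cD_r(\Gamma)^*$, the operators $\gamma_m$ tend to $1$ in norm. So $\gamma_m-1$ is invertible on $\cC_r\otimes R_m^\perp$ for large $m$, and this space has no $\Gamma$-cohomology. Each $R_m$ is an analytic representation of $\Gamma$. Taking the colimit over $m$ and $r$, we obtain
\[
 \BB_J(S\times T)^{\Rla\Gamma}=\varinjlim_mR_m^{\Rla\Gamma}=\varinjlim_mR_m .
\]
On $R_m$, up to a common sign, $\partial_1$ and $\partial_2$ are $t$ and $u$ times the derivation $[w]\,d/d[w]$.
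\end{proof}

\subsection{Comparing the two Lie algebra actions}

We recall the description of $\cM$ by modifications \cite[Propositions~5.1.6 and~6.3.9]{SW}. Let $\mathbb D$ be the covariant isocrystal of the Lubin--Tate formal module. The module $\mathbb D\otimes_{\breve{\mathbb Q}_p}B_J$ is free of rank $n$ over $F\otimes B_J$, with endomorphism ring $D\otimes B_J$. On $X$ let
\[
 \mathcal V=\ker\bigl(\mathbb D\otimes_{\breve{\mathbb Q}_p}\BB_J\longrightarrow\cO_X(1)\otimes_{\cO_X}\Oh\bigr),
\]
where the map is $\theta$ followed by the universal quotient. Over $\cM$ there is an $F$-linear isomorphism
\[
 \Omega\colon F^n\otimes\BB_J\xrightarrow{\ \sim\ }\mathcal V,\qquad
 \Omega(dyg)=d\,\Omega(y)\,g\quad(d\in D^\times,\ g\in G).
\]
The sheaf $\mathcal V$ contains $t(\mathbb D\otimes_{\breve{\mathbb Q}_p}\BB_J)$. So for $x\in\mathfrak h$ we have $t\,\Omega^{-1}x\Omega\in\mathfrak g\otimes\BB_J(T)$. For an analytic Banach representation $Y$ of $K$, this element acts on $Y\otimes\BB_J(T)$ and commutes with the diagonal action of $K$.

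\begin{proposition}\label{prop:cartan}
On the cohomology of $W=R\Gamma(K,Y\otimes\BB_J(T))$, we have $t\cdot x=t\,\Omega^{-1}x\Omega$ for all $x\in\mathfrak h$.
\end{proposition}

\begin{proof}
We work on the $v$-site. Let $\mathcal G$ be the sheaf on $U$ obtained by descending $Y\otimes\BB_J$ from $T$, so that $W=R\Gamma(U,\mathcal G)$.

\emph{Step 1: the disc $S$ acts on $(U,\mathcal G)$.} Let $\mathcal I\to X$ be the sheaf of $F$-linear isomorphisms $F^n\otimes\BB_J\simeq\mathcal V$. It is a right $\mathrm{GL}_n(F\otimes\BB_J)$-torsor. The group $(D\otimes\BB_J)^\times$ acts on it on the left, covering its action on $X$ through $\theta$.

For large $s$, the group $\mathcal K_s=1+p^sM_n(\cO_F)\otimes_{\Zp}\BB_J^\circ$ acts on $Y\otimes\BB_J$ by exponentiating the action of $\mathfrak g$. This is compatible with the action of $K$, so $\mathcal K=K\mathcal K_s$ acts. Then $\mathcal T=\Omega(T)\mathcal K\subset\mathcal I|_U$ is a $\mathcal K$-torsor, and $\mathcal G=\mathcal T\times^{\mathcal K}(Y\otimes\BB_J)$.

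The norm of $\log[w]\in\BB_J(S_\eta)$ tends to $0$ with $\eta$. For small $\eta$ we thus get a homomorphism
\[
 e\colon S_\eta\to(D\otimes\BB_J)^\times,\qquad e(w)=\exp\bigl(u^{-1}\log[w]\cdot x\bigr),
\]
whose image preserves $U$. We claim that it preserves $\mathcal T$ once $\eta$ is small enough.

Let $Z_\eta$ be the space of triples $(w,y,y')\in S_\eta\times T\times T$ such that $e(w)$ sends the image of $y$ in $U$ to that of $y'$. It is an affinoid perfectoid $K$-torsor over $S_\eta\times T$. On it, define $g\in\mathrm{GL}_n(F\otimes\BB_J(Z_\eta))$ by
\[
 e(w)\Omega(y)=\Omega(y')g .
\]
The limit of the $Z_\eta$ is $Z_0=T\times K$, and there $g$ is the projection to $K$. The partition of $Z_0$ by the class of $g$ modulo $p^{s+1}$ extends to a partition of some $Z_\eta$ into open and closed sets.

On the piece labelled by $k\in K$, the coordinates of $p^{-s}(k^{-1}g-1)$ have spectral norm less than $1$ over $Z_0$. The Berkovich spectra of the $\BB_J(Z_\eta)$ are compact, and their intersection is the spectrum of $\BB_J(Z_0)$. So the same bound holds over $Z_\eta$ for small $\eta$. Then $g\in\mathcal K$, which proves the claim. Fix such an $S=S_\eta$. It acts on $\mathcal T$, and hence on the pair $(U,\mathcal G)$.

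\emph{Step 2: the action of $\Gamma$.} We may shrink $\Gamma$. The element $e(w_0^c)=\exp(cx)$ lies in $H$, and it acts on $\mathcal G$ in the usual way because $\Omega$ is equivariant.

The element $e(\varepsilon^c)=\exp(ctx/u)$ acts trivially on $X$. It sends $\Omega$ to $\Omega\kappa_c$, where $\kappa_c=\exp(cu^{-1}t\,\Omega^{-1}x\Omega)$. So it acts on $Y\otimes\BB_J(T)$ as the linear operator $\kappa_c$, which is norm continuous in $c$.

Together with Lemma~\ref{lem:swap}, this shows that $W$ is locally analytic for $\Gamma$. On its cohomology,
\[
 \partial_2=x,\qquad u\partial_1=t\,\Omega^{-1}x\Omega .
\]

\emph{Step 3: the orbit map.} Pullback along the action $S\times U\to U$ gives a $B_J$-linear map
\[
 W\longrightarrow R\Gamma(S\times U,\mathcal G)=R\Gamma\bigl(K,Y\otimes\BB_J(S\times T)\bigr).
\]
It is $\Gamma$-equivariant when $\Gamma$ acts on the target through $S$ alone. Restriction to $w=1$ is a left inverse. Since $W$ is locally analytic, the map factors equivariantly through
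\[
 R\Gamma\bigl(K,Y\otimes\BB_J(S\times T)^{\Rla\Gamma}\bigr),
\]
and $H^*(W)$ injects into the cohomology of this complex. By Lemma~\ref{lem:disc}, $t\partial_2=u\partial_1$ holds there, so it holds on $H^*(W)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:inf}}

Let $z\in Z(\mathfrak g)$ have degree $d$. Then $t^d\jmath(z)$ is a polynomial over $B_J$ in elements $tx$ with $x\in\mathfrak h$. Conjugation by $\Omega$ carries $\jmath(z)$ to $z$. So Proposition~\ref{prop:cartan} shows that $t^d\jmath(z)$ acts on $H^*(W)$ as $t^d$ times the action of $z$ on $Y$.

Let $Y$ run through the Banach stages of $C^{\la}(K)$, and put $\mathcal A=\BB_J(T)^{\Rla K}$. Write $\check z$ for the antipode of $z$. On $C^{\la}(K)$, the action of $z$ by right translation equals that of $\check z$ by left translation. Hence
\[
 t^d\bigl(\jmath(z)-\check z\bigr)=0\quad\text{on }H^*(\mathcal A).
\]

By \cite[Theorem~6.2.1]{DRC}, the cone $\Oh(T)^{\Rla K}$ of $t$ on $\mathcal A$ is concentrated in degree $0$. So $t$ is injective on $H^0(\mathcal A)$ and surjective on $H^i(\mathcal A)$ for $i>0$. The operator $\jmath(z)-\check z$ commutes with $t$. It therefore vanishes on every $H^i(\mathcal A)$.

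By \eqref{eq:la}, $R\Gamma(U,\cF_\Pi\otimes\BB_J)=R\Gamma(K,\Pi\otimes\mathcal A)$. This gives a spectral sequence with
\[
 E_2^{j,i}=H^j\bigl(K,\Pi\otimes H^i(\mathcal A)\bigr)\subset H^j\bigl(\mathfrak g,\Pi\otimes H^i(\mathcal A)\bigr).
\]
By Wigner's lemma, $z\otimes1$ and $1\otimes\check z$ agree on Lie algebra cohomology. So $\jmath(z)-z$ vanishes on $E_2$. This spectral sequence and the \v Cech spectral sequence lie in ranges independent of $\Pi$. The theorem follows for our special interval $J$.

The assertion passes to subintervals of such $J$ by \eqref{eq:shrink}, since $\Qp\langle x\rangle$ is flat. It also passes to Frobenius translates. Every compact rational interval is a finite union of consecutive intervals obtained in this way, so Mayer--Vietoris gives the assertion for all $\BB_J$. The case $\sB=\Qp$ then follows from \eqref{eq:fund}. \qed

\end{document}
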